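\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\bbR}{\mathbb R}\newcommand{\bbZ}{\mathbb Z}\newcommand{\bbN}{\mathbb N}
\newcommand{\E}{\mathbb E}\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cN}{\mathcal N}
\newcommand{\sg}{\mathsf g}\newcommand{\fm}{\mathfrak m}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\la}{\lambda}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Completeness of the Toda Conservation Laws]{Completeness of the Local Conservation Laws of the Toda Lattice in Thermal Equilibrium}
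\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37K10, 37K60, 82C05; Secondary 47B36, 60G55.}
\keywords{Toda lattice, conservation laws, extensive observables, Drude weight.}
\begin{abstract}
We prove that, at every temperature and pressure, the local conservation laws of the Toda lattice span all of its extensive conserved quantities, and that they determine the long-time limit of every spatially summed correlation function.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to show that the known local conservation laws of the Toda lattice are complete. For real sequences $a>0$ and $b$ on $\bbZ$, the Toda equations read
\begin{equation}\label{toda}
\dot a_n=a_n(b_{n+1}-b_n),\qquad \dot b_n=2(a_n^2-a_{n-1}^2).
\end{equation}
They are equivalent to $\dot L=[P,L]$, where $L=aS^++a^-S^-+b$, $P=aS^+-a^-S^-$, $S^\pm$ are the shifts, and $a^-=S^-a$. Gesztesy and Holden \cite{GH} gave a recursive construction of polynomial densities $\rho_{+,j}$ and currents $J_{+,0,j}$ such that
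\begin{equation}
\partial_t\rho_{+,j}+(S^+-I)J_{+,0,j}=0,\quad j\in\bbN,
\end{equation}
and did the same for the higher Toda flows. They also showed that $j\rho_{+,j}$ equals $\hat f_j(n)=(\delta_n,L^j\delta_n)$ up to a total difference. One more conserved density is $\ln a$. Their construction does not say whether there are others. A further conserved density need not be polynomial, smooth, or of finite range, so the question has to be posed in a space that allows for all of this.

The standard choice is the Hilbert space $\cH$ of extensive observables (see \cite{Do,Sp91}). Let $\mu$ be a thermal equilibrium state (cf.\ Hypothesis \ref{hyp}), and let $\tau$ be the shift acting on functions of $(a,b)$. Then $\cH$ is the completion, modulo null vectors, of the real local functions in $L^2(\mu)$ with respect to
\begin{equation}\label{ip}
\ip fg=\sum_{n\in\bbZ}\Cov(f,\tau^ng).
\end{equation}
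Constants and total differences are null vectors. The Toda flow $T_t$ induces a unitary group $U_t$ on $\cH$. Let $P_\cQ$ be the orthogonal projection onto
\begin{equation}
\cQ=\overline{\operatorname{span}}\,\{\ln a_0,\ \rho_{+,j}(0),\ j\in\bbN\}
=\overline{\operatorname{span}}\,\{\ln a_0,\ \hat f_j(0),\ j\in\bbN\}\subset\cH .
\end{equation}
The conservation laws say that $U_t$ fixes $\cQ$ pointwise. We prove (cf.\ Theorem \ref{main}) that
\begin{equation}\label{result}
\lim_{t\to\pm\infty}\ip{U_tf}{g}=\ip{P_\cQ f}{P_\cQ g},\quad f,g\in\cH .
\end{equation}
In particular,
\begin{equation}
\{\xi\in\cH\mid U_t\xi=\xi\text{ for all }t\in\bbR\}=\cQ ,
\end{equation}
there are no oscillating extensive modes, and the Mazur bound built from the local conservation laws is an equality for every observable. No time average is needed in \eqref{result}, and the temperature and pressure are arbitrary.

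The proof is organized around the subspace $\cN\subset\cH$ spanned by divergences of vector fields that move the eigenvectors of $L$ along the lattice while fixing the eigenvalues. First, $U_t$ tends weakly to zero on $\cN$, because distinct eigenvectors travel at distinct velocities (cf.\ Theorem \ref{decay}). Second, $\cN^\perp\subseteq\cQ$ (cf.\ Theorem \ref{complete}). Here we use that the half-line spectral data form a Poisson process, and show that a vector in $\cN^\perp$ is asymptotically a linear statistic of this process.

Completeness of the local charges underlies the generalized hydrodynamics of the Toda lattice, for which we refer to Spohn \cite{Sp20,Sp23}. Doyon \cite{Do} proved general projection theorems onto the invariant subspace of $\cH$, which leave that subspace unidentified. The closest result known to us is that of Ampelogiannis and Doyon \cite{AD}. They prove the analog of \eqref{result} for a chain of free fermions, using Wick's theorem, and point out the difficulty of the problem for interacting systems. For the Toda lattice, Aggarwal \cite{Ag1,Ag2} defined quasiparticles through localized eigenvectors and determined their velocities. Aggarwal and Nicoletti obtained the current fluctuations and two-point functions of the local charges \cite{AN1}, and the hydrodynamic limit \cite{AN2}. The asymptotic results in \cite{Ag2,AN1,AN2} assume sufficiently low density. They describe quasiparticles and the known charges and currents, rather than arbitrary observables. Temporal mixing in $L^2(\mu)$, which involves no sum over space, was recently proved for KdV with white noise data \cite{KdV}.

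To our knowledge, the invariant subspace of $\cH$ has not previously been determined for the Toda lattice at any temperature or pressure. Several ingredients are borrowed. The quasiparticle picture is that of \cite{Ag1}, and Lemma \ref{velocity} is a qualitative version, valid at all densities, of the main result of \cite{Ag2}. The link with $\beta$-ensembles is due to Spohn \cite{Sp20}, and the Poisson description rests on the work of Nakano, Trinh, and Trinh \cite{NTT}. The slow cutoff in Section \ref{s5} is the device of Mermin and Wagner \cite{MW}. The resampling in Section \ref{s6} is modeled on proofs of the Boltzmann--Gibbs principle for stochastic lattice gases (see \cite{Sp91}).

\section{The thermal Toda lattice in a nutshell}

The following is assumed in the entire paper.

\begin{hypothesis}\label{hyp}
Let $\theta>0$. Under $\mu$ the variables $a_n,b_n$, $n\in\bbZ$, are independent, $b_n$ is standard normal, and $a_n^2$ has the $\operatorname{Gamma}(\theta)$ density $x^{\theta-1}e^{-x}/\Gamma(\theta)$.
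\end{hypothesis}

Here $\theta$ is the pressure divided by the temperature. A general inverse temperature $\beta$ reduces to this case by the scaling $(a,b,t)\mapsto(\beta^{1/2}a,\beta^{1/2}b,\beta^{-1/2}t)$. There is a $\mu$-preserving flow $T_t$, commuting with the shift, whose orbits solve \eqref{toda}; see \cite{LLL} and \cite[Propositions 2.5, 4.7]{Ag1}.

For an interval $\Lambda\subseteq\bbZ$, let $L_\Lambda$ be the restriction of $L$ to $\ell^2(\Lambda)$. It is a.s.\ essentially self-adjoint by Carleman's criterion. The \emph{variables of} $\Lambda=[m,n]$ are $a_{m-1},b_m,a_m,\dots,b_n,a_n$. Let $\cA_0$ be the span of the $C_c^\infty$ functions of the variables of finite intervals. It is dense in $\cH$. Let $\cA\supset\cA_0$ consist of the local $C^1$ functions with
\[
\|f\|_\cA=\sup|f|+\sup\sum_n\big(a_n|\partial_{a_n}f|+(1+a_{n-1}+a_n)|\partial_{b_n}f|\big)<\infty .
\]

We call $A\in L^2(\mu)$ \emph{quasi-local} if, for some $N$ and $\delta$, there are functions $A_r$ of the variables of $[-r,r]$ with $\|A-A_r\|_2\le\delta r^{-2}$ for $r\ge N$. Any function $B$ of these variables satisfies $\|B\|_\cH^2\le Cr\|B\|_2^2$. A dyadic decomposition therefore shows that $A_r$ converges in $\cH$ to a vector, again denoted by $A$, with
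\begin{equation}\label{ql}
\|A-A_N\|_\cH\le C\delta N^{-3/2},\qquad \|A\|_\cH\le C\big(N^{1/2}\|A\|_2+\delta N^{-3/2}\big).
\end{equation}
For quasi-local functions, \eqref{ip} remains valid and converges absolutely.

Let $T^\Lambda_t$ be the open Toda flow $\dot L_\Lambda=[P_\Lambda,L_\Lambda]$, and let $V^\Lambda(t)$ be the propagator of $\dot\psi=P_\Lambda\psi$.

\begin{lemma}\label{dyn}
$(i)$ If $f\in\cA_0$ or $f$ is a polynomial, then $f\circ T_t$ is quasi-local. The maps $U_tf=f\circ T_t$ extend to a unitary group on $\cH$ which fixes $\cQ$ pointwise.\\
$(ii)$ Let $\Lambda=[-r,r]$, $r\to\infty$. Almost surely, $T^\Lambda_t\to T_t$ coordinatewise, locally uniformly in $t$, and $V^\Lambda(t)$ converges strongly to a unitary operator $V(t)$ with $L(t)V(t)=V(t)L(0)$.
\end{lemma}
\begin{proof}
Fix $t_0$. By \eqref{toda} and stationarity, $\sup_{|t|\le t_0}(a_n+|b_n|)$ has all moments. The entries of the open chain are bounded by the conserved norm $\|L_\Lambda\|$. Thus, outside an event of probability $O(r^{-k})$ for every $k$, both solutions are bounded by $r^{1/2}$ on $\Lambda\times[-t_0,t_0]$. Iterating the integral equations $d$ times bounds their difference at distance $d$ from the ends of $\Lambda$ by $Cr^{1/2}(Ct_0r^{1/2})^d/d!$. This is at most $e^{-r}$ for $d\ge r/2$ and large $r$, which gives quasi-locality and the convergence of $T_t^\Lambda$.

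Invariance of $\mu$ shows that $U_t$ is isometric and that
\[
\ip{U_tA}f=\ip A{U_{-t}f}=\sum_n\Cov\big(\tau^n(A\circ T_t),f\big)
\]
for quasi-local $A$ and $f\in\cA_0$. The group law follows. If $A=\ln a_0$ or $A=\hat f_j(0)$, then $A\circ T_t-A=(\tau-1)B$ with $B\in L^2(\mu)$. The sum for $\ip{U_tA-A}{f}$ then telescopes to zero.

By Borel--Cantelli, $a_n(t)\le C(1+|n|)^{1/2}$ for $|t|\le t_0$ and both flows, with a random $C$ independent of $r$. On a finitely supported vector, the $k$th term of the Dyson series for $V^\Lambda(t)$ or its inverse is thus $O(C^k/\sqrt{k!})$. Hence both converge strongly, and the intertwining relation passes to the limit.
\end{proof}

We write $w(\la)=\ln(e+|\la|)$ and
\[
\nu(\la)=\frac{\Gamma(\theta)}{\sqrt{2\pi}}\,e^{-\la^2/2}\,\Big|\int_0^\infty x^{\theta-1}e^{-x^2/2+i\la x}\,dx\Big|^{-2}.
\]
This density is positive, real analytic in $(\la,\theta)$, and has total mass $\theta$. By the asymptotics of parabolic cylinder functions, $\nu$ is comparable to $(1+|\la|)^{2\theta}e^{-\la^2/2}$, $\nu'/\nu=O(1+|\la|)$, and $\partial_\theta\nu/\nu=O(w)$. We shall use the following known results.

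\begin{theorem}\label{known}
$(i)$ \cite{DE,ABG,DS} Change the law of $a_n^2$ to $\operatorname{Gamma}(\theta(N-n)/N)$, $0\le n<N$. Then the eigenvalues $\la_j$ of $L_{[1,N]}$ have joint density proportional to $\prod_{i<j}|\la_i-\la_j|^{2\theta/N}\prod_je^{-\la_j^2/2}$. For normalized eigenvectors $\psi_j$, the weights $a_0^2\psi_j(1)^2$ are i.i.d.\ $\operatorname{Gamma}(\theta/N)$ and independent of the eigenvalues. The moments of $\nu_N=(\theta/N)\sum_j\delta_{\la_j}$ converge in $L^2$ to those of $\nu$.\\
$(ii)$ \cite{Sp20,Ma} Under $\mu$, the density of states of $L$ is $\partial_\theta\nu$.\\
$(iii)$ \cite{NTT} Under $\mu$, the spectral measure of $(L_\bbN,\delta_1)$ is a Dirichlet process with parameter measure $\nu$. Equivalently, $a_0^2$ times this measure equals $\mathcal M=\sum_{(\la,y)\in\eta}e^{-y}\delta_\la$, where $\eta$ is a Poisson process on $\bbR^2$ with intensity
\[
d\fm=\nu(\la)\kappa(y)\,d\la\,dy,\qquad \kappa(y)=\exp(-e^{-y}).
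\]
\end{theorem}

\section{Localization of eigenvectors}

Eigenvectors are real and normalized, and are extended by zero outside $\Lambda$. Localization for this model is known \cite{KS,Ag1}, but we need a decay rate that grows with the energy.

\begin{lemma}\label{loc}
There are $c,C>0$ such that every $L_\Lambda$ a.s.\ has simple pure point spectrum and its eigenpairs $(\la_j,\psi_j)$ satisfy
\begin{equation}\label{locb}
\E\sum_j|\psi_j(m)\psi_j(n)|\,e^{cw(\la_j)|m-n|}\le C,\quad m,n\in\Lambda .
\end{equation}
\end{lemma}
\begin{proof}
Let $\Lambda$ be finite and $d=n-m\geq0$. For bounded $d$, the claim follows from the moment bounds $\E(\delta_m,L_\Lambda^{2k}\delta_m)\le C_k$. Let $d$ be large and $s>0$ small. Let $u$ solve $Lu=\la u$ and vanish at the first site to the right of $\Lambda$. The ratio $\mathcal R(\la)=u(n)/u(m)$ does not depend on $b_m$. As $b_m$ varies, $d\la_j=\psi_j(m)^2db_m$, and each $\la$ is an eigenvalue with $\psi_j(m)\ne0$ at most once. Hence
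\begin{equation}\label{sa}
\E\sum_j|\psi_j(m)|^{2-s}|\psi_j(n)|^se^{cdw(\la_j)}\le\int_\bbR e^{cdw(\la)}\,\E|\mathcal R(\la)|^s\,d\la .
\end{equation}
We claim that $\E|\mathcal R(\la)|^s\le Ce^{-c_0dw(\la)}$ for some $c_0>0$.

Write $\mathcal R=\prod_{k=m+1}^na_{k-1}/e_k$, where $e_k=\la-b_k-a_k^2/e_{k+1}$. Integrating $|e_ke_{k+1}|^{-s}=|(\la-b_k)e_{k+1}-a_k^2|^{-s}$ over $b_{k+1}$ and then over $b_k$ gives at most $C(e+|\la|)^{-s}$. So $\E|\mathcal R|^s\le C^d(e+|\la|)^{-s\lfloor d/2\rfloor}$, which proves the claim for large $|\la|$.

For bounded $\la$, the vectors $v_k=(u(k),a_ku(k+1))^\top$ satisfy $v_{k-1}=\mathsf T_kv_k$ with the i.i.d.\ matrices
\begin{equation}\label{tm}
\mathsf T_k=\begin{pmatrix}(\la-b_k)/a_{k-1}&-1/a_{k-1}\\ a_{k-1}&0\end{pmatrix},\qquad \E\|\mathsf T_k^{\pm1}\|^{2s}\le e^{Cw(\la)} .
\end{equation}
Their support generates $SL_2(\bbR)$. A standard consequence of Furstenberg's theorem (see \cite{BL} and \cite[Sect.\ 5]{CKM}) is that $\E\|\mathsf T_1\cdots\mathsf T_dv\|^{-s}\le Ce^{-cd}$ for small $s$, uniformly for unit vectors $v$ and $\la$ in a compact set. Integration over $a_m$ and $b_{m+1}$ bounds the conditional mean of $|u(m)|^{-s}$ by $C\|v_{m+1}\|^{-s}$. Since $|u(n)|\le\|v_n\|$, the claim follows.

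Now \eqref{sa}, its mirror image, and $|xy|\le|x|^{2-s}|y|^s+|x|^s|y|^{2-s}$ give \eqref{locb}. The bound passes to infinite $\Lambda$ by strong resolvent convergence and lower semicontinuity of the total variation of spectral measures. It then implies pure point spectrum by the RAGE theorem (see \cite[Ch.\ 7]{AW}). Simplicity follows from the limit point property.
\end{proof}

Let $\operatorname{gap}(L_\Lambda)$ be the least distance between two eigenvalues. Minami's estimate \cite{Mi,CGK}, applied conditionally on $a$, bounds the probability of two eigenvalues in an interval $I$ by $C|\Lambda|^2|I|^2$. Consequently,
\begin{equation}\label{gap}
\mu\big(\operatorname{gap}(L_\Lambda)<\delta\big)\le C|\Lambda|^3\delta+Ce^{-c|\Lambda|^2}.
\end{equation}

\begin{lemma}\label{match}
Let $(\Lambda,\Lambda')$ be $([-r,r],\bbZ)$ or $([1,r],\bbN)$. Outside an event of probability $Ce^{-r^{1/3}}$, some eigenpairs $(\la,\psi)$ of $L_\Lambda$ can be paired one-to-one with eigenpairs $(\la',\psi')$ of $L_{\Lambda'}$ so that, for suitable signs,
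\[
|\la-\la'|+\|\psi-\psi'\|\le e^{-crw(\la)} .
\]
On $|n|\le r/2$, each unpaired eigenvector of either operator is bounded by $e^{-crw}$, with $w$ evaluated at its eigenvalue, and the sum of their squares is at most $e^{-cr}$.
\end{lemma}
\begin{proof}
By \eqref{locb} and \eqref{gap} we may assume that the variables of $\Lambda$ are bounded by $r$, that $\operatorname{gap}(L_\Lambda)\ge e^{-\sqrt r}$, and that both operators satisfy
\begin{equation}\label{sule}
\sum_n\sum_j|\psi_j(m)\psi_j(n)|e^{c_1w(\la_j)|m-n|}\le e^{\sqrt r},\quad m\in\Lambda,
\end{equation}
for a fixed $c_1>0$. Put $c_2=c_1/100$. Suppose $|\psi'(m)|>e^{-c_2rw(\la')}$ for some $|m|\le3r/4$. By \eqref{sule}, the norm of $\psi'$ on $|n|\ge r$ is at most $e^{-c_1rw(\la')/5}$. Its restriction to $\Lambda$ is thus an approximate eigenvector, and by the gap bound $(\la',\psi')$ lies within $e^{-c_1rw(\la')/6}$ of an eigenpair of $L_\Lambda$. Pair these two. Orthogonality makes the pairing one-to-one.

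For $|m|\le 3r/4$, the unpaired $\psi'$ satisfy
\[
\sum\psi'(m)^2\le e^{-c_2r}\sum_n\sum|\psi'(m)\psi'(n)|\le e^{\sqrt r-c_2r}.
\]
The squares of all eigenvectors sum to $1$ at each site. So the unpaired $\psi$ have total squared norm at most $e^{-c_2r/2}$ on $|m|\le3r/4$. If one of them exceeded $e^{-c_2rw(\la)}$ on $|n|\le r/2$, then by \eqref{sule} nearly all of its norm would lie in $|m|\le 3r/4$, a contradiction.
\end{proof}

The next proof uses a two-parameter change of variables in the spirit of \cite{Kl}.

\begin{lemma}\label{pairs}
If $Z\subset\bbR^2$ has Lebesgue measure zero, then a.s.\ no pair $(\la_j,\la_k)$, $j\ne k$, of eigenvalues of $L$ lies in $Z$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be finite, $n$ an interior site, and
\[
W(n)=a_n\big(\psi_j(n)\psi_k(n+1)-\psi_k(n)\psi_j(n+1)\big).
\]
The Jacobian of $(b_n,a_n^2)\mapsto(\la_j,\la_k)$ is $a_n^{-2}\psi_j(n)\psi_k(n)W(n)$. Since $\det(L_\Lambda-\la)$ is affine in $(b_n,a_n^2)$, two prescribed eigenvalues occur for at most one value of $(b_n,a_n^2)$ with nonzero Jacobian. The density of $(b_n,a_n^2)$ times $a_n^2$ is bounded. The area formula gives, for continuous $\Phi\ge0$,
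\[
\E\sum_{j\ne k}|\psi_j(n)\psi_k(n)W(n)|\,\Phi(\la_j,\la_k)\le C\int_{\bbR^2}\Phi .
\]
The same holds with $W(n-1)$, and $W(n)-W(n-1)=(\la_k-\la_j)\psi_j(n)\psi_k(n)$. By Lemma \ref{match} and Fatou's lemma, the measure
\[
\E\sum_{j\ne k}|\la_j-\la_k|\,\psi_j(n)^2\psi_k(n)^2\,\delta_{(\la_j,\la_k)}
\]
for $L$ is absolutely continuous. Finally, $\psi_j\psi_k$ cannot vanish identically. Otherwise $W$ would be constant, hence zero, and $\psi_k$ would vanish at two consecutive sites.
\end{proof}

\section{Eigenvalue flows, divergences}

With a unit vector $\psi\in\ell^2(\bbZ)$ we associate the vector field $X_\psi$ given by
\[
X_\psi a_n=\tfrac12a_n\big(\psi(n+1)^2-\psi(n)^2\big),\quad
X_\psi b_n=a_n\psi(n)\psi(n+1)-a_{n-1}\psi(n-1)\psi(n).
\]
For eigenvectors $\psi_k$ of $L_\Lambda$ we write $X_k=X_{\psi_k}$.

Let $\Lambda=[m,n]$ be finite. Then $X_k$ is the Hamiltonian field of $\la_k$, the infinitesimal form of double commutation \cite{GT}. One has $X_kL_\Lambda=[P_k,L_\Lambda]$, where $2P_k$ is the strictly upper minus the strictly lower triangular part of $\psi_k\psi_k^\top$. Hence $X_k\la_j=0$ and
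\begin{equation}\label{Xpsi}
X_k\psi_j(l)=\tfrac12\psi_k(l)\big(\psi_k,\sgn(\,\cdot-l)\psi_j\big).
\end{equation}
In particular, $X_k\ln\big(a_{m-1}^2\psi_j(m)^2\big)=\delta_{jk}$. Thus the $X_k$ are coordinate fields in Moser's spectral variables \cite{Mo}, and they commute with $T^\Lambda_t$, which is generated by $\sum_k2\la_kX_k$. The field $X_k$ preserves $\prod d\ln a_l\,db_l$, $\sum_l\ln a_l$, and $\tr L_\Lambda^2$. So its divergence with respect to $\mu$ is
\begin{equation}\label{bdry}
a_n^2\psi_k(n)^2-a_{m-1}^2\psi_k(m)^2 .
\end{equation}

For $\Lambda=\bbZ$ we take \eqref{Xpsi} as a definition. An \emph{elementary family} is $u_j=(\psi_j,\sg\psi_j)$, where $\sg$ is a finite symmetric matrix with entries in $\cA$. We define $X_ku_j$ by \eqref{Xpsi} and the Leibniz rule. We denote by $\tau^mu$ the shifted family, and put $\bar u=\sum_m\tau^mu$ and
\[
p_j(n)=\sum_{m\le n}\psi_j(m)^2,\qquad \sigma=\sum_jp_j(0)\big(1-p_j(0)\big).
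\]
By \eqref{locb}, $\E\sigma<\infty$. From \eqref{Xpsi},
\begin{equation}\label{logistic}
X_j\psi_j(n)^2=p_j(n)\big(1-p_j(n)\big)-p_j(n-1)\big(1-p_j(n-1)\big).
\end{equation}
Parseval's identity and the Cauchy--Schwarz inequality give, with $C$ depending on $\sg$,
\begin{equation}\label{bounds}
\begin{gathered}
\sum_j\big(|u_j|+|X_ku_j|\big)\le C,\qquad \sum_m\big(|(\tau^mu)_j|+|X_j(\tau^mu)_j|\big)\le C,\\
\sum_kX_ku_j=0,\qquad \E\sum_{j,k}|X_ku_j|<\infty .
\end{gathered}
\end{equation}
For the last bound one uses $\sum_{j\ne k}\big(\sum_{m\le n}\psi_j(m)\psi_k(m)\big)^2=\tau^n\sigma$.

For $G_k=(\psi_k,\sg\psi_k)$ we define the \emph{divergence}
\[
D_\sg=\sum_kX_kG_k,
\]
and write $D^\Lambda_\sg$ for the same expression formed with $L_\Lambda$. Labels of eigenvectors are carried along by the flow, $\psi_j\circ T_t=V(t)\psi_j$, and we set $X_k(u_j\circ T_t)=(X_ku_j)\circ T_t$ and $X_k(f\circ T_t)=(X_kf)\circ T_t$.

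\begin{lemma}\label{ibp}
$(i)$ Suppose the indices and variables of $\sg$ lie in $[-N,N]$, $N\ge2$, and its entries have $\cA$-norm at most $N^p$. Then
\[
\|D_\sg-D_\sg^{[-r,r]}\|_2\le CN^{p+C}e^{-r^{1/3}/2},\quad r\ge4N .
\]
$(ii)$ Let $A=f\circ T_t$ with $f\in\cA$, or $A=\sum_ju_j\,(u'_j\circ T_t)$ with elementary $u,u'$. Then
\begin{equation}\label{ibpf}
\E[AD_\sg]=-\E\sum_kG_kX_kA .
\end{equation}
\end{lemma}
\begin{proof}
In every volume, $X_kG_k=\Phi(\psi_k)$, where
\begin{equation}\label{Phi}
\Phi(\psi)=\big(\psi,(X_\psi\sg)\psi\big)+2(X_\psi\psi,\sg\psi),\qquad X_\psi\psi(l)=\tfrac12\psi(l)\big(\psi,\sgn(\,\cdot-l)\psi\big).
\end{equation}
On the unit sphere, $\Phi$ has Lipschitz constant at most $N^{p+C}$ and is bounded by $N^{p+C}\sum_{|l|\le N+1}\psi(l)^2$. So $(i)$ follows from Lemma \ref{match}.

For $\Lambda=[-r,r]$, ordinary integration by parts gives \eqref{ibpf} with an extra term coming from \eqref{bdry}. This term tends to zero by \eqref{locb}. By Lemma \ref{match} and Borel--Cantelli, each $\psi_j$ is a.s.\ the $\ell^2$ limit of its partners. By Lemma \ref{dyn} the same holds at time $t$. So every summand in \eqref{ibpf} converges. The tails of the sums over $j$ and $k$ are controlled, via Cauchy--Schwarz, by the tails of $\sum_j\psi_j(l)^2=1$ at finitely many sites $l$, and are therefore uniformly small. Bounded convergence completes the proof.
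\end{proof}

In particular, $D_\sg$ is quasi-local and has mean zero. We define
\[
\cN=\overline{\{D_\sg\}}\subset\cH ,
\]
where $\sg$ runs through all finite symmetric matrices with entries in $\cA$.

\section{Local conservation laws and decay in time}\label{s5}

Consider families $c=(c_j)$, that is, functions of $(a,b)$ and an eigenvalue $\la_j$ of $L$. On shift-invariant families, $\hE c=\E\sum_j\psi_j(0)^2c_j$ defines a probability measure. Inserting $\sum_n\psi_j(n)^2=1$ and shifting, one finds
\begin{equation}\label{mt}
\E\sum_j\alpha_jc_j=\hE(\bar\alpha c),\qquad \bar\alpha=\sum_m\tau^m\alpha,
\end{equation}
for any family $\alpha$ for which either side converges absolutely. The choice $\alpha_j=\psi_j(0)^2\circ T_t$ shows that $\hE$ is invariant under $T_t$.

Let $x_j=\sum_nn\psi_j(n)^2$ be the position of $\psi_j$. For $\im z>0$ put
\[
M(z)=\int\frac{\nu(\la)\,d\la}{\la-z},\qquad \gamma(z)=\int\ln|\la-z|\,\partial_\theta\nu(\la)\,d\la-\E\ln a_0 .
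\]
Since $\nu$ and $\partial_\theta\nu$ are real analytic, $M$ and $\gamma$ extend continuously to $\bbR$ with real analytic boundary values. Moreover, $\re(\la+2M(\la))\sim\la$ and $\gamma(\la)\sim\ln|\la|$ at infinity. Hence
\[
v(\la)=-\re\big(\la+2M(\la)\big)/\gamma(\la)
\]
is defined outside a discrete set and takes each value only on a discrete set.

\begin{lemma}\label{velocity}
Almost surely, $t^{-1}x_j\circ T_t\to v(\la_j)$ as $t\to\infty$ for all $j$. In particular, $|x_j-x_k|\circ T_t\to\infty$ for all $j\ne k$.
\end{lemma}
\begin{proof}
The derivative $\dot x_j=-2\sum_na_n\psi_j(n)\psi_j(n+1)$ is shift-invariant and $\hE$-integrable. By Birkhoff's theorem, $t^{-1}x_j\circ T_t$ has a finite limit $V_j$. Likewise, $\sum_n|n|\psi_j(n)^2\circ T_t=O(t)$.

To identify $V_j$ we use a real form of the generating conservation law of \cite{GH}. Let $L\psi=z\psi$ with $\psi$ square summable near $+\infty$, where $\im z>0$ or $z=\la_j$. Set
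\[
\varrho_n=\ln\frac{\sum_{m\ge n}|\psi(m)|^2}{\sum_{m>n}|\psi(m)|^2},\qquad
J_n=-\frac{2a_n\re\big(\psi(n)\overline{\psi(n+1)}\big)}{\sum_{m>n}|\psi(m)|^2}.
\]
For the open chain one can normalize $\psi$ by $\dot\psi=P\psi$. Then $J_n=\partial_t\ln\sum_{m>n}|\psi(m)|^2$, so that
\begin{equation}\label{cl}
\dot\varrho_n=J_{n-1}-J_n .
\end{equation}
This passes to $\bbZ$ by Lemma \ref{dyn} and, for $\im z>0$, strong resolvent convergence. With $\beta_n=|z|+|b_{n+1}|+a_{n+1}$, the eigenvalue equation gives
\begin{equation}\label{dom}
|J_n|\le2\beta_n,\qquad 0\le\varrho_n\le\ln(1+\beta_n^2/a_n^2).
\end{equation}
By \eqref{cl} there is a function $\Theta(n,t)$ with $\Theta(0,0)=0$, $\partial_t\Theta(n,t)=J_n\circ T_t$, and $\Theta(n-1,t)-\Theta(n,t)=\varrho_n\circ T_t$. Summation by parts shows that the time derivative of $\sum_n(\psi_j(n)^2\circ T_t)\Theta(n,t)$ is $\Upsilon_j(z)\circ T_t$, where
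\[
\Upsilon_j(z)=\sum_n\big(\psi_j(n)^2J_n+2a_n\psi_j(n)\psi_j(n+1)\varrho_{n+1}\big).
\]
By \eqref{mt} and \eqref{dom}, this series has a $\hE$-integrable majorant which is uniform for $|z|\le|\la_j|+1$.

Fix $z$ with $\im z>0$. The Weyl function $M_n=-a_n\psi(n+1)/\psi(n)$ has mean $M(z)$ by Theorem \ref{known}$(iii)$. The Thouless formula (see \cite{CL}) and Theorem \ref{known}$(ii)$ give $\E\ln|a_n/M_n|=\gamma(z)$. From $\sum_{m>n}|\psi(m)|^2=|\psi(n)|^2\im M_n/\im z$ we obtain
\begin{align*}
\varrho_{n+1}&=2\ln|a_n/M_n|+\ln\im M_n-\ln\im M_{n+1},\\
J_n&=-2\re(2M_n+z-b_n)+\partial_t\ln\im M_n .
\end{align*}
An integrable increment of a stationary process has mean zero. Thus $\E\varrho_n=2\gamma(z)$ and $\E J_n=-2\re(z+2M(z))$.

By \eqref{cl}, $\lim_tt^{-1}\Theta(0,t)$ is shift-invariant, and hence equals $\E J_0$. For each $\delta>0$, the quantity
\[
\sup_n\big(|\Theta(n,t)-\Theta(0,t)+2\gamma(z)n|-\delta|n|\big)
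\]
is finite by the spatial ergodic theorem and is stationary in $t$. So it is $o(t)$ in probability. It follows that the time average of $\Upsilon_j(z)$ equals
\begin{equation}\label{avg}
-2\re\big(z+2M(z)\big)-2\gamma(z)V_j .
\end{equation}

For $z=\la_j$, the function $\Upsilon_j$ is the time derivative of the shift-invariant quantity $\sum_n\psi_j(n)^2\ln\sum_{m>n}\psi_j(m)^2$, which is finite by \eqref{dom}. So its time average is zero. If $z\to\la_j$ nontangentially, then $(\la_j-z)(L-z)^{-1}\delta_l\to\psi_j(l)\psi_j$ in $\ell^2(\bbZ)$, and $(L-z)^{-1}\delta_l$ is proportional to $\psi$ on $[l,\infty)$. Hence $\varrho_n$ and $J_n$ converge to their values at $\la_j$. Take for $z$ a sequence of rational points depending only on $\la_j$. Then $\Upsilon_j(z)\to\Upsilon_j(\la_j)$ in $L^1(\hE)$, so \eqref{avg} tends to zero in $L^1(\hE)$. This proves $V_j=v(\la_j)$, since by Lemma \ref{pairs} a.s.\ no eigenvalue is a zero of $\gamma$. The last assertion follows from Lemma \ref{pairs} with $Z=\{(\la,\la')\mid v(\la)=v(\la')\}$.
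\end{proof}

\begin{theorem}\label{decay}
For $f\in\cH$ and $\xi\in\cN$ one has $\ip{U_tf}{\xi}\to0$ as $t\to\infty$.
\end{theorem}
\begin{proof}
We may assume $f\in\cA_0$ and $\xi=D_\sg$. Let $u_j=(\psi_j,\sg\psi_j)$, and let $(\nabla f)_j=\sum_nX_j\tau^nf$, a bounded shift-invariant family. By \eqref{ibpf} and \eqref{mt},
\[
\ip{U_tf}{D_\sg}=-\hE\big[\bar u\,(\nabla f)\circ T_t\big].
\]
Since $\bar u$ is bounded and $\hE$ is invariant, it suffices to prove two statements.
\begin{enumerate}
\item If $\alpha$ is elementary and $\beta=\bar\alpha$, then $\E\sum_ju_j\,(X_j\beta_j)\circ T_t\to0$.
\item $\nabla f$ is an $L^1(\hE)$ limit of such families $X_j\beta_j$.
\end{enumerate}

Let $\chi(n)=(1-|n|/R)_+$ and $\chi_k=\sum_n\chi(n)\psi_k(n)^2$. By \eqref{logistic}, the divergence belonging to the diagonal matrix $\chi$ is
\[
D_\chi=\sum_n\big(\chi(n)-\chi(n+1)\big)\tau^n\sigma .
\]
This is a difference of two ergodic averages, so $D_\chi\to0$ in $L^1(\mu)$ as $R\to\infty$.

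Apply \eqref{ibpf} to $D_\chi$ with $u'=\tau^m\alpha$ and sum over $m$. The sums converge absolutely by \eqref{bounds} and \eqref{mt}, which also give $\hE\sum_k|X_k\beta_j|<\infty$. Using $\sum_kX_ku_j=0$, we obtain
\begin{align*}
\E\sum_ju_j\,(X_j\beta_j)\circ T_t
&=\E\sum_j(1-\chi_j)u_j\,(X_j\beta_j)\circ T_t+\E\sum_{j,k}(1-\chi_k)(X_ku_j)\,\beta_j\circ T_t\\
&\quad-\E\Big[D_\chi\sum_ju_j\,\beta_j\circ T_t\Big]-\E\sum_{j\ne k}u_j\chi_k\,(X_k\beta_j)\circ T_t .
\end{align*}
The families $\beta_j$ and $X_j\beta_j$ are bounded, and $\chi_k\uparrow1$. By \eqref{bounds}, the first three terms tend to zero as $R\to\infty$, uniformly in $t$. For any $\rho>0$ the last term is at most
\[
C\,\hE\sum_k|X_k\beta_j|\,1_{\{|X_k\beta_j|>\rho\text{ or }|x_j-x_k|>\rho\}}
+\rho\,\E\sum_{j\ne k}|u_j|\chi_k\,1_{\{|x_j-x_k|\circ T_t\le\rho\}}
\]
in absolute value. At fixed $R$ we have $\sum_{j,k}|u_j|\chi_k\le CR$, so the second part tends to zero as $t\to\infty$ by Lemma \ref{velocity}. The first part does not depend on $t$ and vanishes as $\rho\to\infty$. This proves (1).

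For (2), take $\alpha_j=\psi_j(0)^2F_R$ with $F_R=\sum_n\chi(n)\tau^nf$. By \eqref{logistic},
\[
X_j\beta_j=\sum_{n,m}\psi_j(m)^2\chi(n-m)X_j\tau^nf+\sum_mp_j(m)\big(1-p_j(m)\big)\tau^m(F_R-\tau F_R).
\]
The first sum converges boundedly to $(\nabla f)_j$. The second has $L^1(\hE)$ norm at most $\E[\sigma|F_R-\tau F_R|]$. This tends to zero, because $F_R-\tau F_R$ is bounded by $2\sup|f|$ and has mean zero and variance $O(1/R)$.
\end{proof}

\section{Poisson coordinates and completeness}\label{s6}

We now regard functions of $a_0,b_1,a_1,\dots$ as functionals of the Poisson process $\eta$ of Theorem \ref{known}$(iii)$. Points are written $z=(\la,y)$, and $\Delta_zA=A(\eta+\delta_z)-A(\eta)$. For the Mecke formula, the chaos expansion, and the Poincar\'e inequality we refer to \cite[Chs.\ 4, 18]{LP}. Let $\eta_r$ be the finite configuration $\{(\la_j,-\ln(a_0^2\psi_j(1)^2))\}_j$ formed with $L_{[1,r]}$.

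Below, $Y$ is a large power of $2$, $Y_0=Y^{1/10}$, and
\begin{gather*}
R_Y=\{|\la|\le Y,\ -Y\le y\le Yw(\la)\},\\
S_b=R_Y\cap\{y\ge Y_0\},\qquad S_s=R_Y\cap\{y\le Y_0^2\}.
\end{gather*}
The vertical section of $R_Y$ has $\kappa$-mass $\fm_Y(\la)=Yw(\la)+O(1)$.

For $S=R_Y,S_b,S_s$, let $\pi,\pi_b,\pi_s$ be the orthogonal projections in $L^2(R_Y,\fm)$ which average over the vertical sections of $S$ and act as the identity outside $S$. Let $\Pi,\Pi_b,\Pi_s$ be the operators which average a functional of $\eta\cap R_Y$ over an independent resampling of the $y$-coordinates of all points in $S$, within their sections. These are orthogonal projections. As one checks on functionals $\prod_{z\in\eta}(1+u(z))$, they act on the $k$th chaos by $\pi^{\otimes k}$, $\pi_b^{\otimes k}$, $\pi_s^{\otimes k}$.

A functional $A$ of $\eta\cap R_Y$ is called \emph{tame} if, for every finite configuration $\eta$ in $R_Y$, both $|A(\eta)|$ and the total variation of $z\mapsto A(\eta+\delta_z)$ along each horizontal or vertical line are at most $(Y+\#\eta)^p$. The exponent $p$ is independent of $Y$, and $O$-terms may depend on it. If $A$ is tame, so is $\Pi_bA$. We write $A^\eps$ for the mollification of $A$, obtained by averaging over independent displacements of all points, with a smooth density supported in the disc of radius $\eps$.

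\begin{lemma}\label{tame}
There is a $C_0$, depending only on $\theta$, with the following property. If $A$ is tame, $m$ is large in terms of $p$, and $A_r=A^{\eps}(\eta_r)$ with $\eps=r^{-m}$, then $\|A-A_r\|_2=O(r^{-2})$ for $r\ge N:=\lceil C_0Y\rceil$. In particular, $A$ is quasi-local and
\begin{equation}\label{tameH}
\|A\|_\cH\le CY^{1/2}\|A\|_2+O(Y^{-1}),
\end{equation}
where $C$ depends only on $\theta$.
\end{lemma}
\begin{proof}
Displace the points one at a time. The Mecke formula, the boundedness of $\nu\kappa$, and the variation bound give $\E|A-A^\eps|=O(\eps Y^{p+C})$. Interpolation with the $L^4$ bound gives $\|A-A^\eps\|_2=O(r^{-2})$ for large $m$.

The functional $A^\eps$ depends only on the points within distance $\eps$ of $R_Y$. Its derivatives are bounded by $\eps^{-1}$ times a polynomial in $Y$ and their number. A point of $\eta$ or $\eta_r$ in $R_{2Y}$ comes from an eigenvector with $a_0|\psi(1)|\ge e^{-Yw(\la)}$. If $C_0$ is large, Lemma \ref{match} shows that, outside an event of probability $Ce^{-r^{1/3}}$, each such point is paired with a point of the other configuration at distance at most $e^{-cr/2}$. Hence $\|A^\eps(\eta)-A^\eps(\eta_r)\|_2=O(r^{-2})$. Now \eqref{tameH} follows from \eqref{ql}.
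\end{proof}

The next lemma connects resampling with the space $\cN$.

\begin{lemma}\label{key}
If $A$ is tame, then $\dist_\cH(A-\Pi_bA,\cN)=O(Y^{-1})$.
\end{lemma}
\begin{proof}
Put $B=A-\Pi_bA$, and let $B_N=B^\eps(\eta_N)$ be its approximant from Lemma \ref{tame}. Resample the points of $S_b$ one after another, in order of increasing $\la$. This writes $B$ as a telescoping sum
\[
B(\eta)=\sum_{z\in\eta}u(z,\eta-\delta_z),
\]
where $u$ is polynomially bounded, vanishes for $z\notin S_b$, and satisfies $\int u\kappa\,dy=0$. Therefore $G=\int_{-\infty}^yu\kappa\,dy'$ also vanishes for $z\notin S_b$. Let $G^\eps$ be its mollification in all points, including $z$.

Let $z_j=(\la_j,y_j)$ be the points of $\eta_N$, let $\varphi_j$ be the eigenvectors of $L_{[1,N]}$, and put $G_j=G^\eps(z_j,\eta_N-\delta_{z_j})$. By the discussion after \eqref{Xpsi}, $X_{\varphi_j}=-\partial_{y_j}$ on functions of $\eta_N$. Since $0\le1-\kappa\le e^{-Y_0}$ on $S_b$,
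\begin{equation}\label{BN}
B_N=-\sum_jX_{\varphi_j}G_j+O(N^Ce^{-Y_0}).
\end{equation}

Let $\zeta=\zeta_1\zeta_2$ be a smooth cutoff with polynomially bounded derivatives. Here $\zeta_1$ depends only on the $\la_j$, equals $1$ if $\operatorname{gap}(L_{[1,N]})\ge2\delta$, and vanishes if the gap is less than $\delta=N^{-m'}$. The factor $\zeta_2$ equals $1$ if all variables of $[1,N]$ are bounded by $N$, and vanishes if one exceeds $2N$ in modulus. Since $X_{\varphi_j}\zeta_1=0$, \eqref{gap} allows us to fix $m'$ so large that replacing $G_j$ by $\zeta G_j$ in \eqref{BN} costs $O(N^{-2})$ in $L^2$.

We claim that the entries of
\[
\sg=\zeta\sum_jG_j\,\varphi_j\varphi_j^\top
\]
have $\cA$-norm at most $N^C$. On the support of $\zeta$, perturbation theory bounds the derivatives of $\la_j$ and $\varphi_j$ with respect to $b_l$ and $\ln a_l$ by $N^C$. To treat $y_j$, choose $n$ with $\varphi_j(n)^2\ge1/N$, and use
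\[
y_j=2\ln\big|\det(\la_j-L_{[1,n-1]})\big|-2\ln|a_0\cdots a_{n-1}\varphi_j(n)| .
\]
Each eigenvalue of $L_{[1,n-1]}$ is either an eigenvalue $\la_k\ne\la_j$ or a zero of $x\mapsto\sum_k\varphi_k(n)^2/(\la_k-x)$. In both cases its distance from $\la_j$ is at least $\delta/(4N)$. So the derivatives of $y_j$ are at most $N^C$ as well, which proves the claim.

Now let $\Lambda=[-4N,4N]$. Only indices $j$ with $z_j$ within distance $\eps$ of $S_b$ contribute to $\sg$ and its derivatives. Discard an event of probability $O(N^{-k})$ for every $k$. Then for such $j$ we have $a_0|\varphi_j(1)|\le e^{-Y_0/3}$ and, by \eqref{sule}, $a_N|\varphi_j(N)|\le e^{-cN}$. By \eqref{gap} we may also assume $\operatorname{gap}(L_\Lambda)\ge e^{-\sqrt{Y_0}}$. Thus $\varphi_j$ is an approximate eigenvector of $L_\Lambda$. It lies within $e^{-Y_0/5}$ of one eigenvector of $L_\Lambda$, and its overlap with each of the others is at most $e^{-Y_0/5}$.

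The function $\Phi$ in \eqref{Phi} is the sum over $j$ of
\[
\Phi_j(\psi)=X_\psi(\zeta G_j)\,(\varphi_j,\psi)^2+2\zeta G_j\,(\varphi_j,\psi)\big((X_\psi\varphi_j,\psi)+(\varphi_j,X_\psi\psi)\big),
\]
where $X_\psi\varphi_j$ is the derivative of $\varphi_j$ along $X_\psi$. Each $\Phi_j$ is $N^C$-Lipschitz, is bounded by $N^C|(\varphi_j,\psi)|$, and satisfies $\Phi_j(\varphi_j)=X_{\varphi_j}(\zeta G_j)$. Summing over the eigenvectors of $L_\Lambda$ gives
\[
D^\Lambda_\sg=\sum_jX_{\varphi_j}(\zeta G_j)+O(N^Ce^{-Y_0/5}).
\]
On the discarded event all terms are $O(N^C)$. Hence $\|B_N+D^\Lambda_\sg\|_2=O(N^{-2})$. By \eqref{ql} and Lemmas \ref{ibp}$(i)$ and \ref{tame}, $\|B+D_\sg\|_\cH=O(Y^{-1})$.
\end{proof}

\begin{lemma}\label{local}
Let $f\in\cA_0$, and let $F$ be a sum of distinct translates of $f$, all depending only on the variables of $[1,n]$.\\
$(i)$ $|\partial_yF(\eta+\delta_z)|\le C_f$, and $\E[F\mid\eta\cap R_Y]$ is tame if $n=O(Y)$.\\
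$(ii)$ There is a $C_1$, depending only on $\theta$, such that for $Y\ge C_1n$ and every $k$,
\[
\int_{\bbR^2\setminus R_Y}(1+|\la|)^k\,\E\big(|\Delta_zF|+|\Delta_zF|^2\big)\,d\fm=O(n^{-k}).
\]
In particular, $\|F-\E[F\mid\eta\cap R_Y]\|_2=O(n^{-k})$ for every $k$.
\end{lemma}
\begin{proof}
Let $\psi$ be the eigenvector belonging to the added point $z$. As in finite volume, $\partial_y=-X_\psi$ on the Jacobi coefficients. Let $K(\la)$ be the sum of the squares of the orthonormal polynomials of $\mathcal M$ of degree at most $n$. The rank one formula for Christoffel functions gives $\sum_{l\le n+1}\psi(l)^2=e^{-y}K/(1+e^{-y}K)$, and $|X_\psi F|$ is at most $C_f$ times this sum. Integration in $y$ yields
\begin{equation}\label{Dz}
|\Delta_zF|\le C_f\min\big\{n,\ln(1+e^{-y}K(\la))\big\}.
\end{equation}
By \eqref{tm}, $\E K(\la)^s\le e^{Cnw(\la)}$ for small $s$. So $\E(|\Delta_zF|+|\Delta_zF|^2)\le C_fe^{-sy+Cnw(\la)}$. Together with \eqref{Dz} and the decay of $\nu$ and $\kappa$, this gives $(ii)$. The last assertion is the Poincar\'e inequality.

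Adding $z$ changes the Hankel matrices of the moments of $\mathcal M$ by rank one terms. Hence $a_l^2$ and $b_l$, $l\le n$, are rational functions of degree $O(n)$ in $\la$ and in $e^{-y}$. Along any horizontal or vertical line they have $O(n)$ intervals of monotonicity. Since $f$ is a sum of compactly supported smooth functions, $F$ has variation $O(n^2)$ along such lines. This proves tameness.
\end{proof}

For $F$ as above, put $k_F(\la)=\int_\bbR\E[\Delta_{(\la,y)}F]\,\kappa(y)\,dy$. For a real polynomial $\phi$, define the polynomial
\[
\mathcal K\phi(\la)=\la\phi(\la)-\phi'(\la)-2\int\frac{\phi(\la)-\phi(x)}{\la-x}\,\nu(x)\,dx .
\]

\begin{lemma}\label{charges}
One has
\begin{align}
-\int k_F\,(\phi\nu)'\,d\la&=\sum_{l\ge1}\Cov\big(F,(\delta_l,(\mathcal K\phi)(L_\bbN)\delta_l)\big),\label{loop}\\
\int k_F\,\partial_\theta\nu\,d\la&=\sum_{l\ge0}\Cov(F,\ln a_l^2).\label{stretch}
\end{align}
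The functions $(\phi\nu)'/\nu$ and $\partial_\theta\nu/\nu$ span a dense subspace of $L^2(w\nu)$.
\end{lemma}
\begin{proof}
First replace $F$ by $A=\exp(i\int q\,d\mathcal M)$ with a real polynomial $q$. This is a local function, and
\[
\E A=\exp\Big(-\int\ln(1-iq)\,\nu\,d\la\Big),\qquad k_A=-\ln(1-iq)\,\E A .
\]
Both sides of \eqref{stretch} equal $\partial_\theta\E A$.

For \eqref{loop} we use the ensemble of Theorem \ref{known}$(i)$. There the conditional mean of $A$ given the eigenvalues is $\Psi=\exp(-\int\ln(1-iq)\,d\nu_N)$. Integration by parts gives $\E\sum_j\phi(\la_j)\partial_{\la_j}\Psi=\Cov(A,\Sigma)$, where
\[
\Sigma=\sum_j\big(\la_j\phi(\la_j)-\phi'(\la_j)\big)-\frac\theta N\sum_{i\ne j}\frac{\phi(\la_i)-\phi(\la_j)}{\la_i-\la_j}
\]
has mean zero. As $N\to\infty$, the left side tends to $\int\phi k_A'\nu\,d\la$. The quantity $\Sigma$ is a quadratic polynomial in the traces $\tr L_{[1,N]}^k$. Each trace is a fixed local polynomial plus a part independent of $A$, and $(\theta/N)\tr L_{[1,N]}^k\to\int\la^k\nu\,d\la$ in $L^2$. So $\Cov(A,\Sigma)$ tends to the right side of \eqref{loop}.

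The variables of $[1,n]$ are related to the moments of $\mathcal M$ of order at most $2n$ by a diffeomorphism onto an open set. By Fourier inversion, both identities extend to $C_c^\infty$ functions of these variables. Finally, $F$ is a pointwise limit of such functions, together with its derivatives, with bounded $\cA$-norms. These functions satisfy \eqref{Dz} with a uniform constant, so dominated convergence applies.

For the density statement, let $k\in L^2(\nu/w)$ annihilate all $(\phi\nu)'$ and $\partial_\theta\nu$. The distribution $\nu k'=(\nu k)'-\nu'k$ has an entire Fourier transform, all of whose Taylor coefficients vanish. So $k$ is constant, and $\int\partial_\theta\nu\,d\la=1$ forces $k=0$.
\end{proof}

\begin{theorem}\label{complete}
$\cN^\perp\subseteq\cQ$.
\end{theorem}
\begin{proof}
Let $\xi\perp\cN$ with $\|\xi\|_\cH\le1$. By Lemma \ref{key},
\begin{equation}\label{inv}
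\ip\xi{A-\Pi_bA}=O(Y^{-1})\quad\text{for tame }A .
\end{equation}
In this proof, $C$ depends only on $\theta$.

\emph{Step 1: The action of $\xi$ on linear statistics.} Let $k$ be supported in $[-Y,Y]$, with supremum and variation at most $Y^p$, and put $\|k\|_*^2=\int k^2w^{-1}\nu\,d\la$. The compensated sum
\[
I_Y(k)=\int_{R_Y}\frac{k(\la)}{\fm_Y(\la)}\,d(\eta-\fm)
\]
is tame, and $\|I_Y(k)\|_2^2\le2\|k\|_*^2/Y$. By \eqref{tameH}, $\|I_Y(k)\|_\cH\le C\|k\|_*+O(Y^{-1})$.

The kernel of $A=I_Y(k)-I_{2Y}(k)$ has vertical mean zero and is bounded by $C|k|/(Yw)$. The part of a section outside $S_b$ has mass at most $CY_0$. Working at scale $2Y$, we get $\|\Pi_bA\|_2\le CY_0^{1/2}Y^{-1}\|k\|_*$. So \eqref{inv} and \eqref{tameH} give $|\ip\xi A|\le CY^{-9/20}\|k\|_*+O(Y^{-1})$. This is summable over dyadic scales. Hence $\lim_Y\ip\xi{I_Y(k)}$ exists for every compactly supported $k$ of bounded variation, and is bounded by $C\|k\|_*$. By the Riesz theorem there is an $h_\xi\in L^2(w\nu)$ with
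\begin{equation}\label{hxi}
\ip\xi{I_Y(k)}=\int h_\xi k\,\nu\,d\la+O\big(Y^{-9/20}\|k\|_*+Y^{-1}\big).
\end{equation}

\emph{Step 2: Approximate invariance under resampling.} Fix $\eps\in(0,1)$ and $f\in\cA_0$ with $\|f-\xi\|_\cH<\eps$. Let $F$ be the sum of all translates of $f$ that depend only on the variables of $[1,2N]$, $N=\lceil C_0Y\rceil$. For tame $A$, only boundedly many translates of $f$ that are correlated with $A_N$ are missing from $F$. Thus Lemma \ref{tame} gives, for large $Y$,
\begin{equation}\label{Fxi}
|\Cov(F,A)-\ip\xi A|\le C\eps Y^{1/2}\|A\|_2+O(Y^{-1}).
\end{equation}

Let $B=\E[F\mid\eta\cap R_Y]-\E F$. It is tame, and $\|B\|_2\le CY^{1/2}$ for large $Y$. For $A=B-\Pi_bB$ we have $\|A\|_2^2=\Cov(F,A)$. So \eqref{inv} and \eqref{Fxi} imply $\|B-\Pi_bB\|_2\le C\eps Y^{1/2}$.

Resampling in $S_s$ moves $O(Y_0^2)$ points by $O(Y_0^2)$ each, in the sense of moments. By Lemma \ref{local}$(i)$, $\|B-\Pi_sB\|_2=O(Y_0^4)=o(Y^{1/2})$.

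Fix $\la$, and split the section of $R_Y$ at $Y_0$ and $Y_0^2$ into three pieces with masses $m_1,m_2,m_3$, from bottom to top. Modulo constants, functions in the range of $\pi_b$ are supported on the first piece, and those in the range of $\pi_s$ on the third. By Cauchy--Schwarz their correlation is at most $(m_1/m_2)^{1/2}$, which is below $1/2$ for large $Y$. Thus $\|\pi_b\pi_s-\pi\|\le1/2$, and taking tensor powers gives $\|\Pi_b\Pi_s-\Pi\|\le1/2$. Therefore
\begin{equation}\label{full}
\|B-\Pi B\|_2\le2\big(\|B-\Pi_bB\|_2+\|B-\Pi_sB\|_2\big)\le C\eps Y^{1/2}.
\end{equation}

\emph{Step 3: Only the first chaos contributes.} Let $g\in\cA_0$. Let $Y_1\to\infty$ through powers of $2$, and put $n=\lfloor Y_1/(3C_1)\rfloor$ and $Y=KY_1$, where $K$ is a large fixed power of $2$. Set
\[
G=\sum_{l=n+1}^{2n}\tau^lg,\qquad G_1=\E[G\mid\eta\cap R_{Y_1}]-\E G .
\]
Then $\|G_1\|_2\le n^{1/2}\|g\|_\cH+O(1)$. By Lemma \ref{local}$(ii)$,
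\[
n\ip fg=\Cov(F,G)=\E[BG_1]+o(1).
\]
By \eqref{full}, replacing $G_1$ by $\Pi G_1$ costs at most $C\eps K^{1/2}n\|g\|_\cH+o(n)$.

The chaos kernels of $G_1$ are supported in powers of $R_{Y_1}$. On functions supported in $R_{Y_1}$ one has $\|\pi\|^2\le\sup\fm_{Y_1}/\fm_Y\le2/K$. So the components of $\Pi G_1$ of order two and higher have total norm at most $(2/K)\|G_1\|_2$. Their contribution to $\E[B\,\Pi G_1]$ is at most $CK^{-1/2}n\|g\|_\cH+o(n)$.

The first order component is $I_Y(k_n)$, where
\[
k_n(\la)=\int_\bbR1_{R_{Y_1}}(\la,y)\,\E[\Delta_{(\la,y)}G]\,\kappa(y)\,dy .
\]
By the proof of Lemma \ref{local}, $k_n$ has polynomially bounded supremum and variation. By Cauchy--Schwarz and Bessel's inequality,
\begin{equation}\label{kn}
\|k_n\|_*\le CY_1^{1/2}\|G_1\|_2\le Cn\|g\|_\cH+o(n).
\end{equation}
Also $\|I_Y(k_n)\|_2\le\|G_1\|_2$. Applying \eqref{Fxi} and \eqref{hxi} to $\E[BI_Y(k_n)]=\Cov(F,I_Y(k_n))$, we arrive at
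\[
\limsup_{n\to\infty}\Big|\ip\xi g-\frac1n\int h_\xi k_n\nu\,d\la\Big|\le C\big(\eps K^{1/2}+K^{-1/2}\big)\|g\|_\cH .
\]
The left side depends on neither $\eps$ nor $K$. Letting $\eps\to0$ and then $K\to\infty$ shows that it vanishes.

\emph{Step 4: Identification.} Let $h$ be a finite linear combination of the functions $-(\phi\nu)'/\nu$ and $\partial_\theta\nu/\nu$. Let $q_h\in\cQ$ be the corresponding combination of $(\delta_0,(\mathcal K\phi)(L)\delta_0)$ and $\ln a_0^2$. By Lemmas \ref{local}$(ii)$ and \ref{charges}, $n^{-1}\int hk_n\nu\,d\la\to\ip{q_h}g$. Step 3 and \eqref{kn} then give
\[
|\ip{\xi-q_h}g|\le C\|h_\xi-h\|_{L^2(w\nu)}\|g\|_\cH,\quad g\in\cA_0 .
\]
Hence $\|\xi-q_h\|_\cH\le C\|h_\xi-h\|_{L^2(w\nu)}$. By the density statement in Lemma \ref{charges}, $\xi\in\cQ$.
\end{proof}

We can now prove the result announced in the introduction.

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}. Then $U_t\to P_\cQ$ weakly as $t\to\pm\infty$. In particular:\\
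$(i)$ A vector of $\cH$ is conserved by the Toda flow if and only if it belongs to $\cQ$.\\
$(ii)$ If $t\ne0$, then $U_t$ has no eigenvectors in the complexification of $\cQ^\perp$.\\
$(iii)$ If each of $f,g$ is a polynomial or belongs to $\cA_0$, then
\[
\lim_{t\to\pm\infty}\sum_{n\in\bbZ}\Cov(f\circ T_t,\tau^ng)=\ip{P_\cQ f}{P_\cQ g}.
\]
\end{theorem}
\begin{proof}
By Lemma \ref{dyn}, $U_t$ is the identity on $\cQ$. By Theorem \ref{complete}, $\cQ^\perp\subseteq\cN$. So Theorem \ref{decay} gives $\ip{U_tf}g\to0$ as $t\to\infty$ for all $f\in\cH$ and $g\in\cQ^\perp$. This is the asserted weak convergence as $t\to\infty$, and $U_{-t}=U_t^*$ covers $t\to-\infty$. Statements $(i)$--$(iii)$ follow at once.
\end{proof}

\begin{remark}
Applied to the currents $J_{+,0,j}$ of \cite{GH}, part $(iii)$ shows that their Drude weights exist as ordinary limits and equal the Mazur bound formed with $\ln a$ and the $\rho_{+,j}$. The proof gives no rate of convergence. It covers the flow \eqref{toda} in the thermal states. Decay under the higher flows of the hierarchy, and generalized Gibbs states, are not treated here.
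\end{remark}

\end{document}
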